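\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[Infinite Time Blow-up for 3D MHD System on Periodic Boxes]
{Infinite Time Blow-up of Small Smooth Solutions of 3D Viscous MHD System without magnetic diffusion on Periodic Boxes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct global smooth solutions of the three dimensional incompressible viscous MHD system without magnetic diffusion on periodic boxes whose magnetic field tends to infinity, as $t\to\infty$, in $L^p$ for every $p>2$. The fluid starts from rest, and the initial field is arbitrarily close in $C^\infty$ to any given constant. The growth can exceed any prescribed subpolynomial rate, and for small $H^m$ data it is polynomial. In particular, the symmetry assumption of Pan, Zhou and Zhu cannot be removed without losing even the boundedness of the solution.
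\end{abstract}

\maketitle

\section{Introduction}
A perfectly conducting viscous fluid carries its magnetic field lines with it. Viscosity is then the only source of dissipation, and it reaches the magnetic field only indirectly. A basic question is whether this indirect damping keeps a small smooth disturbance from becoming singular. We study this question for the system
\begin{equation}\label{mhd}
\begin{cases}
B_t+u\cdot\nabla B=B\cdot\nabla u,\\
u_t+u\cdot\nabla u-\Delta u+\nabla P=B\cdot\nabla B,\\
\nabla\cdot u=\nabla\cdot B=0,\\
u(0,x)=u_0(x),\quad B(0,x)=B_0(x),
\end{cases}
\end{equation}
on the periodic box $\T^3=(\R/2\pi\mathbb{Z})^3$. The unknowns are the velocity $u$, the magnetic field $B$ and the total pressure $P$. The energy identity bounds $B$ in $L^2$ for all time.

Small data are well understood when both viscosity and resistivity are present \cite{DL,ST}. With neither of them, localized perturbations of a constant field in the whole space give global solutions \cite{BSS}, although a finite time singularity for the ideal system has recently been announced \cite{Ideal}. The system \eqref{mhd} lies between these two cases. It is locally well-posed \cite{FMRR}. A nonzero constant field is stable under suitably localized perturbations in the whole space \cite{LXZ,RWXZ,XZ,AZ}, and in a slab that the field crosses \cite{TW}.

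On $\T^3$, the stability theorems for a constant field need an extra hypothesis. Pan, Zhou and Zhu \cite{PZZ} took a vertical background field and assumed that
\begin{equation}\label{parity}
u_{0,1},\,u_{0,2},\,B_{0,3}\ \text{ are even in }x_3,\qquad
u_{0,3},\,B_{0,1},\,B_{0,2}\ \text{ are odd in }x_3.
\end{equation}
They proved that perturbations which are small in $H^{2s+1}$, $s\ge5$, give global solutions whose magnetic field stays close to the constant in $H^{2s}$. The regularity was lowered in \cite{JXY}, and a compressible version is in \cite{LLWX}. Chen, Zhang and Zhou \cite{CZZ} required instead that the mean field be Diophantine. As explained in \cite{PZZ}, the condition \eqref{parity} excludes the two dimensional problem near the zero field, which is unsolved. This leaves two questions. Is \eqref{parity} only a device for avoiding an open problem, or do small solutions really become large without it? And does any $L^p$ norm beyond the energy stay bounded?

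The known growth results do not decide these questions. The norm inflation in \cite{CNY,WYY,BGG,Wa} occurs in spaces of low regularity. The inflation in \cite{DKZ} occurs near a Couette flow, which supplies energy. The work closest to ours is that of Beekie, Friedlander and Vicol \cite{BFV} on Moffatt's relaxation model \cite{Mo} with Darcy's law. They found solutions independent of $x_3$ whose current is unbounded in time; see also \cite{MN}. In those examples the field itself stays bounded, by a maximum principle.

We answer both questions: the amplitude of the field can tend to infinity, and no $L^p$ norm with $p>2$ survives. To our knowledge, these are the first solutions of \eqref{mhd} with small smooth data whose magnetic field is unbounded. We write $x_h=(x_1,x_2)$ and $e_3=(0,0,1)$. We consider initial data
\begin{equation}\label{data}
u_0=0,\qquad B_0=\big(\lambda V(x_h),\,\theta_0(x_h)\big),
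\end{equation}
where $V$ is a planar field to be constructed. We assume only that
\begin{equation}\label{assume}
0<\lambda\le1,\qquad \theta_0\in C^\infty(\T^2),\qquad \partial_2\theta_0(0)\neq0 .
\end{equation}
For example, $\theta_0=1+\lambda\sin x_2$ gives $B_0=e_3+\lambda(V,\sin x_2)$.

Our main results are the following.

\begin{theorem}\label{thm1}
Let $\Phi:[2,\infty)\to[1,\infty)$ satisfy $\log\Phi(t)/\log t\to0$ as $t\to\infty$. There is a divergence free field $V\in C^\infty(\T^2;\R^2)$ with zero mean such that, for all data \eqref{data}--\eqref{assume}, the system \eqref{mhd} has a unique global smooth solution, and
\begin{equation}\label{growth}
\lim_{t\to\infty}\frac{\|B(t)\|_{L^p(\T^3)}}{\Phi(t)}=\infty\qquad\text{for every }2<p\le\infty .
\end{equation}
Moreover $\max B_3(t)\to+\infty$ and $\min B_3(t)\to-\infty$. At the same time $u(t)\to0$ in $L^2$, and $B(t)$ converges in $L^2$ to a bounded magnetostatic equilibrium.
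\end{theorem}

\begin{theorem}\label{thm2}
Let $m\ge3$ be an integer. There is a divergence free field $V\in H^m(\T^2;\R^2)$ with zero mean such that, for all data \eqref{data}--\eqref{assume}, the system \eqref{mhd} has a unique global solution in $C([0,\infty);H^m)$. For every $2<p\le\infty$ and all sufficiently large $t$,
\begin{equation}\label{poly}
\|B(t)\|_{L^p(\T^3)}\ge t^{\frac{1-2/p}{2m-2}}\,(\log t)^{-150}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
Let $\bar B\in\R^3$ be any constant vector. Every neighborhood of $(0,\bar B)$ in $C^\infty(\T^3)$ contains the initial data of a global smooth solution of \eqref{mhd} such that $\|B(t)\|_{L^p}\to\infty$ for all $p>2$ and $\|B(t)\|_{H^\sigma}\to\infty$ for all $\sigma>0$.
\end{corollary}

\begin{remark}
For small $\lambda$, the data $B_0=e_3+\lambda(V,\sin x_2)$ satisfy all the hypotheses of \cite{PZZ} except the oddness of $B_{0,1}$ and $B_{0,2}$. In the class $H^{11}$ used there, Theorem \ref{thm2} gives growth of $\|B\|_{L^\infty}$ like $t^{1/20}$, up to logarithms. The planar part of our solutions is stationary. So even a complete solution of the two dimensional problem would not restore boundedness. Corollary \ref{cor} is consistent with \cite{CZZ}, because the mean of our field has a rational direction.
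\end{remark}

\begin{remark}
The singularity in these theorems forms at $t=\infty$. We do not settle whether a smooth solution of \eqref{mhd} can blow up in finite time, in three dimensions or in two.
\end{remark}

We absorb $\lambda$ into $V$ and look for solutions of the form
\begin{equation}\label{ansatz}
u=\big(0,0,w(t,x_h)\big),\qquad B=\big(V(x_h),\theta(t,x_h)\big),
\end{equation}
where $V$ is divergence free and $V\cdot\nabla V$ is a gradient. This is the classical two-and-a-half dimensional reduction \cite{Yu}, used for magnetic relaxation in \cite{BFV}. The system \eqref{mhd} becomes the linear system
\begin{equation}\label{red}
\begin{cases}
\theta_t=V\cdot\nabla w,\\
w_t-\Delta w=V\cdot\nabla\theta,\\
w(0)=0,\quad\theta(0)=\theta_0 .
\end{cases}
\end{equation}
Introduce the vertical displacement $\zeta(t)=\int_0^tw\,d\tau$. Integration in time gives
\begin{equation}\label{int}
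\theta=\theta_0+V\cdot\nabla\zeta,\qquad
w-\Delta\zeta=\nabla\cdot\Big(V\int_0^t\theta\,d\tau\Big).
\end{equation}

The difficulty is that \eqref{red} is a contraction in $L^2$ and has no growing modes. Large values of $\theta$ can come only from moving energy into a small region. We achieve this by reading \eqref{int} as an electrostatic problem for $\zeta$, with $V$ a sum of circular vortices with disjoint supports. On a strong vortex, $\zeta$ is almost constant along each circle, so the vortex acts on $\zeta$ as a perfect conductor. On a weak vortex, $\theta$ stays close to $\theta_0$ in $L^2$ for a long time, and the vortex acts as a dipole source. Two chains of $n$ nearly touching conductors carry the potential difference created by such a source to a gap of size $2^{-n}$, losing only a factor $n$. A second weak vortex in the gap converts the large gradient of $\zeta$ into a large value of $\theta$. A strong ring around the whole arrangement screens it from the rest of the torus, so we may use one arrangement for each $n$.

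The main observation is that only the ratios of the strengths matter. Weakening an arrangement delays its action but does not reduce the amplification. Hence $V$ can be smooth and as small as we like, while the energy that is concentrated comes from the fixed function $\theta_0$.

Two ideas are borrowed from the theory of composite materials. One is the large capacity of the neck between nearly touching conductors, which goes back to Keller \cite{Ke}; see also \cite{BLY}. The other is the loss of higher integrability of the gradient in strongly anisotropic media, shown by Meyers \cite{Me}. All the estimates we need are proved in Section 2.

\section{Concentration estimate and the proof of the main results}

\subsection{Preliminary}
We work on an arbitrary flat torus $\T=\R^2/\Gamma$, as this is needed for Corollary \ref{cor}. We write $D(z,R)$ for an open disc, $\nabla^\perp=(-\partial_2,\partial_1)$, and $\|\cdot\|$ for the $L^2$ norm. Implicit constants and the constant $c>0$ do not depend on $n$ or $t$.

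A \emph{circular vortex} is a field $k(r)e_\phi$ with $k\in C_c^\infty((0,\infty))$, where $(r,\phi)$ are polar coordinates in a disc of $\T$ that contains its support. It is divergence free and has zero mean. Its self-advection is the gradient of $\int_r^\infty k(\tau)^2\tau^{-1}d\tau$.

\begin{proposition}\label{prop1}
Let $V$ be a sum of circular vortices with pairwise disjoint supports, convergent in $H^m(\T)$ with $m\ge3$, and let $\theta_0\in C^\infty(\T)$. Then \eqref{red} has a global solution in $C([0,\infty);H^m)$, and \eqref{ansatz} is the unique solution of \eqref{mhd} in this class. We have
\begin{equation}\label{energy}
\|w(t)\|\le\|\theta_0\|,\qquad\|\theta(t)-\theta_0\|\le2\|\theta_0\|,\qquad\|\nabla\zeta(t)\|\le\|\theta_0\|\,t^{1/2}.
\end{equation}
As $t\to\infty$, $(w,\theta)\to(0,\theta_\infty)$ in $L^2$, where $\theta_\infty$ is bounded and $\nabla\cdot(V\theta_\infty)=0$.
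\end{proposition}

\begin{proof}
\textbf{Step 1.} Since the supports are disjoint, $V\cdot\nabla V$ is a gradient. Hence \eqref{ansatz} solves \eqref{mhd} when $(w,\theta)$ solves \eqref{red}. We write $V\cdot\nabla\theta=\nabla\cdot(V\theta)$ and use that $H^m$ is an algebra, to get
\[
\frac12\frac{d}{dt}\big(\|w\|_{H^m}^2+\|\theta\|_{H^m}^2\big)+\|\nabla w\|_{H^m}^2\le C_m\|V\|_{H^m}\|\theta\|_{H^m}\|\nabla w\|_{H^m}.
\]
Galerkin approximation and Gronwall's inequality give a global solution. Uniqueness for \eqref{mhd} follows from the $L^2$ estimate for the difference of two Lipschitz solutions. The identity
\[
\|w(t)\|^2+\|\theta(t)\|^2+2\int_0^t\|\nabla w\|^2d\tau=\|\theta_0\|^2
\]
and the Cauchy--Schwarz inequality give \eqref{energy}.

\textbf{Step 2.} The set $\{V\ne0\}$ is a disjoint union of open annuli. On each annulus let $\theta_\infty$ be the angular mean of $\theta_0$, and elsewhere let $\theta_\infty=\theta_0$. Integration over circles gives
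\begin{equation}\label{kernel}
\int_\T\theta_\infty\,V\cdot\nabla f\,dx=0\qquad\text{for all }f\in H^1(\T).
\end{equation}
Fix $\varepsilon>0$. Multiply $\theta_0-\theta_\infty$ by radial cut-off functions supported in finitely many of the annuli, and integrate in the angle. This gives a smooth $f$, supported in those annuli, with $\|\theta_0-\theta_\infty-V\cdot\nabla f\|\le\varepsilon$.

By \eqref{kernel} and the energy identity, the solution with data $(0,\theta_0-V\cdot\nabla f)$ stays within $\varepsilon$ of $(0,\theta_\infty)$. By linearity, it remains to show that the solution $(w',\theta')$ with data $(0,V\cdot\nabla f)$ tends to zero. Put $Z=f+\int_0^tw'd\tau$. Then $\theta'=V\cdot\nabla Z$ and
\[
\frac{d}{dt}\Big(\int_\T w'Z\,dx+\frac12\|\nabla Z\|^2\Big)+\|\theta'\|^2=\|w'\|^2 .
\]
Since $w'$ has zero mean, the Poincar\'e inequality shows that the bracket is bounded below and that $\int_0^\infty\|w'\|^2dt<\infty$. Thus the nonincreasing function $\|w'\|^2+\|\theta'\|^2$ is integrable in time, and it tends to zero.
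\end{proof}

We now describe the arrangement of conductors in a model plane with variable $y$. For a large integer $n$ and $1\le j\le n$, set
\begin{equation}\label{param}
a_j=2^{-j-2},\qquad\rho=a_n,\qquad\delta=n^{-12},\qquad\eta=n^{-54},\qquad\mu=n^{-65}.
\end{equation}
The powers of $n$ are not optimized. The discs $D((\pm3a_j,0),a_j)$ are pairwise disjoint, consecutive ones are tangent, and all of them lie in $\{2\rho<|y|<1/2\}$. We shrink them slightly and define
\[
D_j^\pm=D\big((\pm3a_j,0),(1-\delta)a_j\big),\qquad\Omega=D(0,1)\setminus\bigcup_{j,\pm}\overline{D_j^\pm}.
\]
Let $y_*=(0,1/2)$. The two discs $D(0,\rho)$ and $D(y_*,1/8)$ are disjoint and lie in $\Omega$.

Fix $\chi\in C_c^\infty(D(0,1))$, radial, nonincreasing in $|y|$, and equal to $1$ near $0$. We measure the gradient of a function in the central gap by
\[
\ell(f)=\frac1\rho\int\chi\Big(\frac y\rho\Big)\partial_1f\,dy=\int gf\,dy,\qquad g(y)=-\frac1{\rho^2}(\partial_1\chi)\Big(\frac y\rho\Big).
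\]
Note that $|\ell(f)|\le\|\chi\|\,\|\nabla f\|$, that $g$ is odd in $y_1$, and that $g\ge0$ for $y_1>0$.

Let $X$ be the space of functions in $H_0^1(D(0,1))$ that are constant on each $D_j^\pm$, extended by zero to the plane. By the Riesz theorem there is a unique $G\in X$ such that
\begin{equation}\label{G}
\int\nabla G\cdot\nabla f\,dy=\ell(f)\quad\text{for all }f\in X,\qquad\text{and}\quad\|\nabla G\|\le\|\chi\|.
\end{equation}
By uniqueness, $G$ is odd in $y_1$. It solves $-\Delta G=g$ in $\Omega$ and is constant on each boundary circle, so it is smooth up to $\partial\Omega$. Testing \eqref{G} with a function equal to $1$ on one disc and $0$ on the others shows that the flux of $\nabla G$ through each $\partial D_j^\pm$ is zero. The flux through the unit circle is then zero too, since $\int g=0$.

The first lemma says that the chains couple the central gap to the point $y_*$ with almost no loss.

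\begin{lemma}\label{lem1}
For all sufficiently large $n$ we have $\partial_1G(y_*)\ge c/n$.
\end{lemma}

\begin{proof}
Let $U=D(0,1)\cap\{y_1>0\}$. Since $G$ is odd, $G|_U\in H_0^1(U)$. Testing \eqref{G} with $\min(G,0)\mathbf 1_U$ shows that $G\ge0$ in $U$. Let $v_j\ge0$ be the value of $G$ on $D_j^+$.

Let $h$ be equal to $1$ on the closed disc $\overline{D((3a_1,0),a_1/2)}\subset D_1^+$, equal to $0$ on $\partial U$, and harmonic in the rest of $U$. This function does not depend on $n$. It satisfies $0<h\le1$ in $U$, and $\partial_1h(y_*)>0$ by Hopf's lemma.

\textbf{Step 1.} We show that $\max_jv_j\ge c/n$. Let $F$ minimize the Dirichlet integral among the functions in $H_0^1(U)$ that equal $1$ on every $D_j^+$. One competitor is $\gamma(|y|)\min(1,2y_1/|y|)$, where $\gamma=1$ on $[2\rho,1/2]$, $\gamma=0$ outside $(\rho,1)$, and $|\gamma'(r)|\lesssim1/r$. Therefore
\[
\|\nabla F\|^2\lesssim\log(1/\rho)\lesssim n .
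\]
Since $F\le1$, the flux $q_j$ of $\nabla F$ into $D_j^+$ is nonnegative. Green's formula gives $\sum_jq_j=\|\nabla F\|^2$ and
\begin{equation}\label{cap}
\ell(F)=\int_U\nabla F\cdot\nabla G\,dy=\sum_jq_jv_j\lesssim n\max_jv_j .
\end{equation}
On the other hand, $D_n^+=8\rho D_1^+$. The maximum principle gives $F(y)\ge h(y/(8\rho))$ in $8\rho U$, and so
\[
\ell(F)=\int_UgF\,dy\ge\int_{y_1>0}(-\partial_1\chi)(y)\,h(y/8)\,dy=c>0 .
\]
Together with \eqref{cap}, this proves the claim.

\textbf{Step 2.} We show that the $v_j$ are almost equal. For $|y_2|\le\delta^{1/2}a_j/8$, the horizontal segment from $D_{j+1}^+$ to $D_j^+$ at height $y_2$ has length $O(\delta a_j+y_2^2/a_j)=O(\delta a_j)$. Hence
\[
|v_j-v_{j+1}|^2\lesssim\delta a_j\int|\partial_1G(y_1,y_2)|^2dy_1 .
\]
Averaging over these heights gives $|v_j-v_{j+1}|\lesssim\delta^{1/4}\|\nabla G\|\lesssim n^{-3}$. Thus any two of the $v_j$ differ by $O(n^{-2})$, and $v:=\min_jv_j\ge c/n$ for large $n$.

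\textbf{Step 3.} The function $G-vh$ is superharmonic in $U\cap\Omega$ and nonnegative on the boundary of this set. So it is nonnegative there. It vanishes at $y_*\in\partial U$, and we conclude that $\partial_1G(y_*)\ge v\,\partial_1h(y_*)\ge c/n$.
\end{proof}

The displacement $\zeta$ will not be exactly constant on the discs, so we need an approximate form of \eqref{G}. Let $C$ be one of the $2n+1$ boundary circles of $\Omega$. Let $R$ be its radius and $(r,\phi)$ polar coordinates about its center. We set $d_C=1-r/R$ if $C=\partial D_j^\pm$, and $d_C=r-1$ if $C$ is the unit circle. In both cases $d_C>0$ on the side of $C$ away from $\Omega$. Define the thin layers
\[
L_C=\{\eta\le d_C\le2\eta\},\qquad L=\bigcup_CL_C,
\]
and write $\partial_{\tan}=r^{-1}\partial_\phi$ on $L_C$.

\begin{lemma}\label{lem2}
For every $f\in H^1(D(0,2))$,
\[
\Big|\ell(f)-\int\nabla G\cdot\nabla f\,dy\Big|\lesssim\delta^{-1/2}\Big(\eta^{1/2}\|\nabla f\|_{L^2(D(0,2))}+\eta^{-1/2}\|\partial_{\tan}f\|_{L^2(L)}\Big).
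\]
\end{lemma}

\begin{proof}
Near each circle $C$ we use the coordinates $(\xi,\phi)$ with $\xi=\log(r/R)$. They preserve the Dirichlet integral. By Green's formula and the vanishing of the fluxes, the left hand side is at most
\begin{equation}\label{bdry}
\sum_C\|f(0,\cdot)-f_C\|_{L^2_\phi}\,\|\partial_\xi G(0,\cdot)\|_{L^2_\phi},
\end{equation}
where $f_C$ is the mean of $f$ on $C$ and $\partial_\xi G$ is taken from the side of $\Omega$.

The function $G$ is harmonic in an annulus $A_C\subset\Omega$ adjacent to $C$, of width at least $\delta$ in $\xi$. We take $A_C=\{R<r<a_j\}$ for $C=\partial D_j^\pm$, and $A_C=\{3/4<r<1\}$ for the unit circle. These annuli are disjoint. Since $G$ is constant on $C$ and has zero flux, in $A_C$ it has the form
\[
G=\mathrm{const}+\sum_{k\ne0}G_k\sinh(k\xi)\,e^{ik\phi}.
\]
Hence $\|\partial_\xi G(\xi,\cdot)\|_{L^2_\phi}$ is smallest at $\xi=0$, and
\begin{equation}\label{b1}
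\|\partial_\xi G(0,\cdot)\|_{L^2_\phi}^2\le\delta^{-1}\|\nabla G\|_{L^2(A_C)}^2 .
\end{equation}

Next let $E_C=\{0<d_C\le2\eta\}$. These sets are also disjoint. For each $\xi$ in the layer $L_C$, the Poincar\'e inequality on the circle gives
\begin{align*}
\|f(0,\cdot)-f_C\|_{L^2_\phi}&\le\|f(0,\cdot)-f(\xi,\cdot)\|_{L^2_\phi}+\|\partial_\phi f(\xi,\cdot)\|_{L^2_\phi}\\
&\lesssim\eta^{1/2}\|\nabla f\|_{L^2(E_C)}+\|\partial_\phi f(\xi,\cdot)\|_{L^2_\phi}.
\end{align*}
These values of $\xi$ fill an interval of length comparable to $\eta$. Squaring and averaging over it, we get
\begin{equation}\label{b2}
\|f(0,\cdot)-f_C\|_{L^2_\phi}^2\lesssim\eta\|\nabla f\|_{L^2(E_C)}^2+\eta^{-1}\|\partial_{\tan}f\|_{L^2(L_C)}^2 .
\end{equation}
Insert \eqref{b1} and \eqref{b2} in \eqref{bdry}. The Cauchy--Schwarz inequality in $C$ and the bound $\|\nabla G\|\lesssim1$ finish the proof.
\end{proof}

\subsection{\textit{A priori} estimate}
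We now define the planar field. Fix $k\in C_c^\infty((1/2,3))$ with $k=1$ on $[1,2]$. In the model plane, the strong and the weak parts of the $n$-th arrangement are
\[
K_n=\sum_Ck(d_C/\eta)\,e_\phi,\qquad S_n=\nabla^\perp\psi,\quad\psi(y)=\chi\big(8(y-y_*)\big)+\rho\,\chi(y/\rho),
\]
where $e_\phi$ is taken about the center of $C$. All of these are circular vortices with disjoint supports in $D(0,2)$. They have the following properties:
\begin{equation}\label{KS}
K_n=e_\phi\ \text{ on }L,\qquad K_n\cdot\nabla G=0\ \text{ a.e.},\qquad|S_n|\lesssim1 .
\end{equation}

Put $z_n=(n^{-2},0)$ and $r_n=n^{-4}$. If $n_0$ is large, the discs $D(z_n,2r_n)$ with $n\ge n_0$ are disjoint and lie in one coordinate disc of $\T$. Given amplitudes $0<\beta_n\le1$, we set
\begin{equation}\label{V}
V=\sum_{n\ge n_0}V_n,\qquad V_n(x)=\beta_n\,(K_n+\mu S_n)\Big(\frac{x-z_n}{r_n}\Big).
\end{equation}
A vortex whose model radius is comparable to $a$ varies on lengths at least $cr_n\eta a=cn^{-58}a$, and its support has area $O(a^2)$. Summing over the dyadic values $a\ge\rho$, we find for every integer $m\ge2$ that
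\begin{equation}\label{norm}
\|V_n\|_{H^m}\le C_m\,\beta_n\,n^{58m}\,2^{(m-1)n}.
\end{equation}

The next lemma is the heart of the paper. The $n$-th arrangement acts during the time interval
\[
J_n=\big[\,n^{108}\beta_n^{-2},\ n^{110}\beta_n^{-2}\,\big],
\]
and it concentrates energy in the disc $Q_n=D(z_n,r_n\rho)$, whose radius is less than $2^{-n}$.

\begin{lemma}\label{lem3}
Assume that the series \eqref{V} converges in $H^3$, and that $\theta_0\in C^\infty(\T)$ has $\partial_2\theta_0(0)\ne0$. Then, for all sufficiently large $n$ and all $t\in J_n$, the solution of \eqref{red} satisfies
\begin{equation}\label{conc}
\int_{Q_n}|\theta(t)-\theta_0|\,dx\ge c\,n^{-31}\,r_n\rho .
\end{equation}
The constant $c$ and the threshold for $n$ depend on $\theta_0$, but not on the amplitudes.
\end{lemma}

\begin{proof}
For a function $f$ on $\T$ we write $\tilde f(y)=f(z_n+r_ny)$, and we let $G_n(x)=G((x-z_n)/r_n)\in H^1(\T)$. The $L^2$ norms of first derivatives are unchanged by this scaling. Let $b=\mu\beta_n$ be the strength of the two weak vortices, and put $s=bt^{1/2}$. The condition $t\in J_n$ means that
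\begin{equation}\label{s}
n^{-11}\le s\le n^{-10}.
\end{equation}
We first bound $\ell(\tilde\zeta)$ from below, and then convert this into \eqref{conc}.

\textbf{Step 1.} Testing the second equation of \eqref{int} with $G_n$, we obtain
\begin{equation}\label{split}
-\ell(\tilde\zeta(t))=I_1+I_2+I_3+I_4,
\end{equation}
where
\begin{align*}
I_1&=t\int_\T\theta_0\,V\cdot\nabla G_n\,dx,&
I_2&=\int_0^t\!\!\int_\T(\theta(\tau)-\theta_0)\,V\cdot\nabla G_n\,dx\,d\tau,\\
I_3&=\int_\T w(t)\,G_n\,dx,&
I_4&=\int\nabla G\cdot\nabla\tilde\zeta(t)\,dy-\ell(\tilde\zeta(t)).
\end{align*}
By \eqref{KS}, the function $V\cdot\nabla G_n$ is supported in the two weak vortices of the $n$-th arrangement. In particular, the other arrangements do not appear in $I_1$ or $I_2$.

The main term is $I_1$. Changing variables and integrating by parts, we get
\[
I_1=tbr_n\int\tilde\theta_0\,\nabla^\perp\psi\cdot\nabla G\,dy=-tbr_n^2\int\psi(y)\,(\nabla^\perp\theta_0)(z_n+r_ny)\cdot\nabla G\,dy .
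\]
Replacing $\nabla^\perp\theta_0$ by its value at the origin changes the last integral by $O(n^{-2})$. Also $\int\psi\,\partial_2G\,dy=0$, because $\psi$ is even and $G$ is odd in $y_1$. Therefore
\[
I_1=tbr_n^2\Big(\partial_2\theta_0(0)\int\psi\,\partial_1G\,dy+O(n^{-2})\Big).
\]
The function $\partial_1G$ is harmonic in $D(y_*,1/8)$, and $\ell(G)=\|\nabla G\|^2\ge0$. By the mean value property and Lemma \ref{lem1},
\[
\int\psi\,\partial_1G\,dy=\partial_1G(y_*)\int\chi(8y)\,dy+\rho^2\ell(G)\ge\frac cn .
\]
Hence, for large $n$,
\begin{equation}\label{I1}
|I_1|\ge c\,tb\,n^{-9}=c\,t^{1/2}s\,n^{-9}.
\end{equation}

For $I_2$, we use that $|V|\lesssim b$ on the weak vortices and that $\theta-\theta_0=V\cdot\nabla\zeta$. By \eqref{energy} and \eqref{s},
\begin{equation}\label{I2}
|I_2|\lesssim b^2\|\nabla G\|\int_0^t\|\nabla\zeta(\tau)\|\,d\tau\lesssim b^2t^{3/2}=t^{1/2}s^2\le t^{1/2}s\,n^{-10}.
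\end{equation}

For $I_3$, the Poincar\'e inequality gives $\|G_n\|\lesssim1$. Since $t^{1/2}\ge n^{54}$ and $s\ge n^{-11}$,
\begin{equation}\label{I3}
|I_3|\lesssim1\le t^{1/2}s\,n^{-10}.
\end{equation}

For $I_4$, we use the strong vortices. On the image of $L$, the first equation of \eqref{int} reads $\theta-\theta_0=\beta_n\partial_{\tan}\zeta$. By \eqref{energy},
\[
\|\partial_{\tan}\tilde\zeta(t)\|_{L^2(L)}\lesssim\beta_n^{-1}\le n^{-54}t^{1/2}.
\]
Lemma \ref{lem2}, \eqref{param} and \eqref{energy} now give
\begin{equation}\label{I4}
|I_4|\lesssim n^6\big(n^{-27}t^{1/2}+n^{27}n^{-54}t^{1/2}\big)=2t^{1/2}n^{-21}\le2t^{1/2}s\,n^{-10}.
\end{equation}

Each of the bounds \eqref{I2}--\eqref{I4} is smaller than \eqref{I1} by a factor of order $1/n$. So for large $n$, \eqref{split} yields
\begin{equation}\label{ell}
|\ell(\tilde\zeta(t))|\ge c\,t^{1/2}s\,n^{-9}.
\end{equation}

\textbf{Step 2.} In $D(0,\rho)$, the first equation of \eqref{int} becomes
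\[
\tilde\theta-\tilde\theta_0=\frac b{r_n}\nabla^\perp\big[\rho\chi(y/\rho)\big]\cdot\nabla\tilde\zeta .
\]
Multiply by $y_2$ and integrate by parts, using $\nabla^\perp y_2=(-1,0)$. This gives
\[
\int_{D(0,\rho)}y_2\,(\tilde\theta-\tilde\theta_0)\,dy=\frac b{r_n}\int\rho\chi(y/\rho)\,\partial_1\tilde\zeta\,dy=\frac{b\rho^2}{r_n}\,\ell(\tilde\zeta).
\]
Since $|y_2|\le\rho$ in this disc, \eqref{ell} and \eqref{s} imply
\[
\int_{Q_n}|\theta(t)-\theta_0|\,dx\ge b\,r_n\rho\,|\ell(\tilde\zeta(t))|\ge c\,r_n\rho\,s^2n^{-9}\ge c\,n^{-31}r_n\rho .\qedhere
\]
\end{proof}

It remains to make the intervals $J_n$ overlap.

\begin{lemma}\label{lem4}
Under the assumptions of Lemma \ref{lem3}, suppose also that
\begin{equation}\label{ratio}
1\le\beta_n/\beta_{n+1}\le n/2\qquad\text{for all large }n.
\end{equation}
Then every sufficiently large $t$ lies in some $J_n$, and $n\to\infty$ as $t\to\infty$. For such $t$ and $n$, and $2<p\le\infty$,
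\begin{equation}\label{Lp}
\|\theta(t)-\theta_0\|_{L^p}\ge c\,n^{-31}\,2^{(1-2/p)n}.
\end{equation}
Moreover $\max\theta(t)\to+\infty$ and $\min\theta(t)\to-\infty$.
\end{lemma}

\begin{proof}
The left endpoints of the $J_n$ eventually increase to infinity. By \eqref{ratio}, for large $n$,
\[
(n+1)^{108}\beta_{n+1}^{-2}\le\tfrac14(n+1)^{108}n^2\beta_n^{-2}\le n^{110}\beta_n^{-2}.
\]
So consecutive intervals meet, which proves the first assertion. The disc $Q_n$ has radius $r_n\rho<2^{-n}$, and \eqref{Lp} follows from \eqref{conc} and H\"older's inequality.

Finally, $\theta-\theta_0=\nabla\cdot(V\zeta)$ and $V$ vanishes near $\partial Q_n$. Hence $\theta-\theta_0$ has zero mean on $Q_n$, and its positive and negative parts each carry half of the integral in \eqref{conc}. Both therefore have supremum at least $cn^{-31}2^n$.
\end{proof}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}
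In each case we choose amplitudes of the form $\beta_n=\lambda\beta_n^0$, with $\beta_n^0$ independent of $\lambda$ and $\theta_0$. The field $V$ of the theorems is \eqref{V} with $\lambda=1$.

\begin{proof}[Proof of Theorem \ref{thm1}]
Increasing $n_0$ if necessary, define for $n\ge n_0$
\[
\varepsilon_n=\frac1n+\sup_{t\ge n}\frac{\log\Phi(t)}{\log t},\qquad
\Lambda_n=\min\Big(\frac n4,\ \exp\big(\varepsilon_n^{-1/2}\big)\Big),\qquad
\beta_n=\lambda\prod_{i=n_0}^n\Lambda_i^{-1}.
\]
Then $\varepsilon_n$ decreases to $0$, and $\Lambda_n\ge1$ increases to infinity. So \eqref{ratio} holds, and $\beta_n$ decays faster than every exponential. By \eqref{norm}, the series \eqref{V} converges in every $H^m$. Proposition \ref{prop1} gives the global smooth solution and its convergence in $L^2$ to $(0,(\lambda V,\theta_\infty))$. The limit field is bounded and is a magnetostatic equilibrium in the sense of distributions.

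For $t\in J_n$ we have $n\le t\le\lambda^{-2}n^{110}\Lambda_n^{2n}$. Therefore
\[
\log\Phi(t)\le\varepsilon_n\log t\le2n\,\varepsilon_n^{1/2}+\varepsilon_n\log(\lambda^{-2}n^{110})=o(n).
\]
Comparing with \eqref{Lp}, we obtain \eqref{growth}. The statement on the extrema of $B_3=\theta$ is contained in Lemma \ref{lem4}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $\beta_n=\lambda\,2^{-(m-1)n}n^{-58m-2}$. By \eqref{norm}, the series \eqref{V} converges in $H^m$, and Proposition \ref{prop1} gives the global solution. The ratio $\beta_n/\beta_{n+1}$ tends to $2^{m-1}$, so \eqref{ratio} holds. For $t\in J_n$ we have
\[
2^n\le t\le\lambda^{-2}\,n^{116m+114}\,2^{(2m-2)n}.
\]
Since $(116m+114)/(2m-2)\le116$ for $m\ge3$, this gives
\[
n\lesssim\log t,\qquad2^n\ge c\,t^{\frac1{2m-2}}(\log t)^{-116},
\]
with $c$ depending on $\lambda$. Inserting these bounds in \eqref{Lp}, we obtain \eqref{poly} for large $t$.
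\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Approximate $\bar B$ by $\alpha e$, where $\alpha\in\R$ and $e$ is a unit vector parallel to an integer vector. Let $\Pi$ be the orthogonal projection onto $e^\perp$. Then $\Gamma=\Pi(2\pi\mathbb{Z}^3)$ is a lattice in $e^\perp$. A function $f$ on $\T=e^\perp/\Gamma$ defines a function $f\circ\Pi$ on $\T^3$, and this preserves $L^p$ norms up to a constant factor.

The system \eqref{mhd} is invariant under rotations, and the proof of Theorem \ref{thm1} holds on any flat torus $\T$. We apply it with $e$ as the vertical direction and with $\theta_0=\alpha+\lambda\theta_*$, where $\theta_*\in C^\infty(\T)$ is fixed and $\partial_2\theta_*(0)\ne0$. As $\lambda\to0$, the data converge to $(0,\alpha e)$ in $C^\infty$. The statement for $H^\sigma$ follows from the Sobolev embedding of $H^\sigma$ into some $L^p$ with $p>2$.
\end{proof}

\begin{remark}
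For Lipschitz planar fields, the growth rate given by the construction is optimal up to logarithms. Differentiating \eqref{red} once, we find
\[
\frac12\frac{d}{dt}\big(\|\nabla w\|^2+\|\nabla\theta\|^2\big)\le2\|\nabla V\|_{L^\infty}\|\nabla w\|\,\|\nabla\theta\|.
\]
The energy identity then gives $\|\nabla\theta(t)\|\lesssim(1+t)^{1/2}$. By interpolation, $\|\theta(t)\|_{L^p}\lesssim(1+t)^{\frac12-\frac1p}$ for $2<p<\infty$. Conversely, the choice $\beta_n=2^{-n}n^{-60}$ gives $V\in C^1$. The proofs of Lemmas \ref{lem3} and \ref{lem4} use only \eqref{energy} and the weak form of \eqref{int}, so they still apply. The resulting lower bound is $t^{\frac12-\frac1p}$ divided by a power of $\log t$.
\end{remark}

\begin{remark}
If the term $w_t$ is dropped from \eqref{red}, the bounds on $\theta$ and $\zeta$ in \eqref{energy} remain true, and $I_3$ disappears from \eqref{split}. So the same growth occurs for Moffatt's relaxation equations with the Stokes law, which is the case $\gamma=1$ of \cite{BFV}.
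\end{remark}

\begin{thebibliography}{99}

\bibitem{AZ} H. Abidi and P. Zhang, On the global solution of a 3-D MHD system with initial data near equilibrium, \emph{Comm. Pure Appl. Math.} 70 (2017), 1509--1561.

\bibitem{BGG} Y. Ban, B. Guo and M. Guo, Magnetic norm inflation at the $\ell^1$ Besov endpoint for viscous non-resistive incompressible MHD, arXiv:2609.17192.

\bibitem{BLY} E. S. Bao, Y. Y. Li and B. Yin, Gradient estimates for the perfect conductivity problem, \emph{Arch. Ration. Mech. Anal.} 193 (2009), 195--226.

\bibitem{BSS} C. Bardos, C. Sulem and P.-L. Sulem, Longtime dynamics of a conductive fluid in the presence of a strong magnetic field, \emph{Trans. Amer. Math. Soc.} 305 (1988), 175--191.

\bibitem{BFV} R. Beekie, S. Friedlander and V. Vicol, On Moffatt's magnetic relaxation equations, \emph{Comm. Math. Phys.} 390 (2022), 1311--1339.

\bibitem{CNY} Q. Chen, Y. Nie and W. Ye, Sharp ill-posedness for the non-resistive MHD equations in Sobolev spaces, \emph{J. Funct. Anal.} 286 (2024).

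\bibitem{CZZ} W. Chen, Z. Zhang and J. Zhou, Global well-posedness for the 3-D MHD equations with partial diffusion in the periodic domain, \emph{Sci. China Math.} 65 (2022), 309--318.

\bibitem{DKZ} M. Dolce, N. Knobel and C. Zillinger, Large norm inflation of the current in the viscous, non-resistive magnetohydrodynamics equations, arXiv:2410.22804.

\bibitem{DL} G. Duvaut and J.-L. Lions, In\'equations en thermo\'elasticit\'e et magn\'etohydrodynamique, \emph{Arch. Ration. Mech. Anal.} 46 (1972), 241--279.

\bibitem{FMRR} C. L. Fefferman, D. S. McCormick, J. C. Robinson and J. L. Rodrigo, Higher order commutator estimates and local existence for the non-resistive MHD equations and related models, \emph{J. Funct. Anal.} 267 (2014), 1035--1056.

\bibitem{Ideal} Finite-time blowup for 3D ideal magnetohydrodynamics system, preprint, arXiv:2612.33520.

\bibitem{JXY} Q. Jiu, Y. Xie and Z. Yan, Global regularity for non-resistive or non-viscous MHD system on the torus, arXiv:2602.04293.

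\bibitem{Ke} J. B. Keller, Conductivity of a medium containing a dense array of perfectly conducting spheres or cylinders or nonconducting cylinders, \emph{J. Appl. Phys.} 34 (1963), 991--993.

\bibitem{LLWX} L.-A. Li, Q. Li, J. Wu and X. Xu, Global stability of 3D compressible non-resistive MHD: hidden damping and rational background fields, arXiv:2609.14244.

\bibitem{LXZ} F. Lin, L. Xu and P. Zhang, Global small solutions of 2-D incompressible MHD system, \emph{J. Differential Equations} 259 (2015), 5440--5485.

\bibitem{Me} N. G. Meyers, An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations, \emph{Ann. Scuola Norm. Sup. Pisa} 17 (1963), 189--206.

\bibitem{Mo} H. K. Moffatt, Magnetostatic equilibria and analogous Euler flows of arbitrarily complex topology, \emph{J. Fluid Mech.} 159 (1985), 359--378.

\bibitem{MN} S. Mohammadkhani and H. Q. Nguyen, On Moffatt's magnetic relaxation for 2D and 2.5D flows, arXiv:2511.15501.

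\bibitem{PZZ} R. Pan, Y. Zhou and Y. Zhu, Global classical solutions of three dimensional viscous MHD system without magnetic diffusion on periodic boxes, \emph{Arch. Ration. Mech. Anal.} 227 (2018), 637--662.

\bibitem{RWXZ} X. Ren, J. Wu, Z. Xiang and Z. Zhang, Global existence and decay of smooth solution for the 2-D MHD equations without magnetic diffusion, \emph{J. Funct. Anal.} 267 (2014), 503--541.

\bibitem{ST} M. Sermange and R. Temam, Some mathematical questions related to the MHD equations, \emph{Comm. Pure Appl. Math.} 36 (1983), 635--664.

\bibitem{TW} Z. Tan and Y. Wang, Global well-posedness of an initial-boundary value problem for viscous non-resistive MHD systems, \emph{SIAM J. Math. Anal.} 50 (2018), 1432--1470.

\bibitem{WYY} Z. Wan, W. Ye and Z. Yin, Strong ill-posedness for the MHD system in the supercritical regime: inviscid and viscous, arXiv:2608.02330.

\bibitem{Wa} Y. Wang, Magnetic norm inflation below the velocity regularity threshold for viscous non-resistive MHD, arXiv:2611.01124.

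\bibitem{XZ} L. Xu and P. Zhang, Global small solutions to three-dimensional incompressible magnetohydrodynamical system, \emph{SIAM J. Math. Anal.} 47 (2015), 26--65.

\bibitem{Yu} V. I. Yudovich, On the loss of smoothness of the solutions of the Euler equations and the inherent instability of flows of an ideal fluid, \emph{Chaos} 10 (2000), 705--719.

\end{thebibliography}

\end{document}
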